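\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Extended states and the sharp decay threshold]{Extended states for the random Schr\"odinger operator on $\Z^d$ ($d\ge3$) with decaying Bernoulli potential: the sharp decay threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $H_\omega=-\Delta+v_n\omega_n+U_n$ on $\Z^d$, where the $\omega_n$ are independent signs and $U=\mathcal O(v^2)$ is a deterministic renormalization. For $v_n=\kappa|n|^{-\alpha}$, extended states at zero energy were known for $d\ge5$ and $\alpha>\frac14$. We construct them, and prove $G(n,n')\asymp|n-n'|^{2-d}$, for all $\alpha>0$ if $d\ge4$ and all $\alpha>\frac12$ if $d=3$. This confirms a conjecture of Bourgain. We also find the exact threshold. For radially nonincreasing $v$, a small multiple of $v$ admits a solution bounded between two positive constants if and only if $v_n=\mathcal O((\log|n|)^{-2/d})$ for $d\ge5$, $v_n=\mathcal O((\log|n|)^{-1})$ for $d=4$, and $\sum v_n^2|n|^{-2}<\infty$ for $d=3$. For $d\ge4$ and arbitrary bounded $v$, the criterion is the boundedness of the first Born term. The proof combines the ground state transform, concentration of measure, and a fixed point argument for $U$.
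\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Anderson model \cite{And58} is the Schr\"odinger operator on $\Z^d$ with an i.i.d.\ potential. It is localized at strong disorder and near the spectral edges \cite{FS83,AM93}, while extended states are expected at weak disorder when $d\ge3$. For uniformly distributed potentials, absolutely continuous spectrum on an energy interval was recently obtained in the preprint \cite{OAI26}. This paper concerns a different, pointwise form of delocalization: a solution that is uniformly close to a constant, together with a Green's function that decays like the free one.

Such solutions were found by Bourgain for the decaying potential $\kappa|n|^{-\alpha}\omega_n$. In one dimension, $\alpha=\frac12$ separates point spectrum from absolutely continuous spectrum \cite{KLS98}. Bourgain \cite{Bou03} went below this exponent for $d\ge5$. If $\alpha>\frac13$ and $\kappa$ is small, then after adding a deterministic potential $\mathcal O(\kappa^2|n|^{-2\alpha})$ there is, with high probability, a bounded nondecaying solution at energy zero. His proof renormalizes the Born series to fourth order, following an idea of Spencer \cite{Spe93} (see also \cite{Elg09}). He conjectured that the result holds for every $\alpha>0$, and later outlined a proof of the absence of dynamical localization in that range \cite{Bou08}.

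Liu, Shi and Zhang \cite{LSZ25} carried the expansion to sixth order and reached $\alpha>\frac14$ for $d\ge5$, with the bound $|G(n,n')|\lesssim|n-n'|^{2-d+\varepsilon}$. They also found a sixth-order term that obstructs their method at $\alpha=\frac16$. We know of no later improvement. Expansions of unbounded order have since been controlled for a related model on the four-dimensional torus \cite{DS26}, with a conclusion about convergence in law.

Here we prove Bourgain's conjecture, treat the dimensions $3$ and $4$ as well, and determine how much decay is really needed.

\subsection{Main results}
We use the following notation, always with $d\ge3$.
\begin{itemize}
\item $|n|=\max\{1,|n_1|,\dots,|n_d|\}$, $\ell(n)=\log(2|n|)$, and $A_k=\{n:2^k\le|n|<2^{k+1}\}$ for $k\ge0$. The symbols $\wedge,\vee$ denote minimum and maximum.
\item The constants $c,C$ and those in $\lesssim,\asymp$ depend only on $d$, unless stated otherwise.
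\item $\Delta f(n)=\sum_{m\sim n}(f(m)-f(n))$, $G_0=(-\Delta)^{-1}$, and $\sigma=G_0(0,0)$.
\item A \emph{Green's function} of $H$ is a kernel $G$ such that, for every $n'$, the function $G(\cdot,n')$ is the unique solution of $Hu=\delta_{n'}$ that tends to zero at infinity.
\end{itemize}
Let $\omega=\{\omega_n\}$ be i.i.d.\ uniform signs, let $v:\Z^d\to[0,\infty)$ and $U:\Z^d\to\R$ be deterministic, and set
\begin{equation}\label{model}
H_\omega=-\Delta+(v_n\omega_n+U_n)\delta_{n,n'}.
\end{equation}
We measure the envelope $v$ by
\[
\|v\|_*=\begin{cases}
\sup_n\ell(n)^{2/d}\,v_n,&d\ge5,\\[2pt]
\sup_n\ell(n)\,v_n,&d=4,\\[2pt]
\big(\sum_{k\ge0}2^k\max_{n\in A_k}v_n^2\big)^{1/2},&d=3,
\end{cases}
\qquad\text{and put}\qquad q=2\vee\frac d2 .
\]

\begin{thm}\label{main}
There are $\kappa_0,\delta_0,c,C>0$, depending only on $d$, with the following property. If $\|v\|_*\le\kappa\le\kappa_0$, then there is a deterministic $U$ with
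\begin{equation}\label{Uasym}
|U_n-\sigma v_n^2|\le C\kappa v_n^2\qquad(n\in\Z^d)
\end{equation}
such that, for each $\delta\in[C\kappa,\delta_0]$, the following hold with probability at least $1-\exp(-c(\delta/\kappa)^q)$.
\begin{itemize}
\item[(i)] $H_\omega\ge0$ has a Green's function, and $|G(n,n')-G_0(n,n')|\le C\delta\,G_0(n,n')$ for all $n,n'$.
\item[(ii)] There is $\zeta>0$ with $H_\omega\zeta=0$ and $\|\log\zeta\|_\infty\le\delta$.
\end{itemize}
\end{thm}

\begin{rmk}
\begin{itemize}
\item For $v_n=\kappa|n|^{-\alpha}$ we have $\|v\|_*\lesssim_\alpha\kappa$ whenever $\alpha>0$ ($d\ge4$) or $\alpha>\frac12$ ($d=3$). The choice $\delta=\sqrt\kappa$ gives the conclusions of \cite[Theorems 1.1 and 1.2]{LSZ25} in this whole range, with no loss $\varepsilon$ and with a stretched exponential probability bound.
\item No regularity of $v$ is assumed. For instance, when $d\ge5$ one may take $v=\lambda\one_{\{|n|\le L\}}$ with $L\le\exp(c\lambda^{-d/2})$.
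\end{itemize}
\end{rmk}

The small coupling and the exceptional event can both be removed.

\begin{thm}\label{asthm}
Suppose $\|v\one_{\{|n|>R\}}\|_*\le\kappa_0$ for some $R$. Then there is a deterministic $U$ with $|U|\le Cv^2$ such that, almost surely, $H_\omega$ has a Green's function with $|G(n,n')|\le C_\omega|n-n'|^{2-d}$, and $H_\omega\zeta=0$ has a bounded solution with $\liminf_{|n|\to\infty}\zeta(n)\ge\frac12$.
\end{thm}

This applies to $v_n=\kappa|n|^{-\alpha}$ for \emph{every} $\kappa>0$ and the same range of $\alpha$. Next we show that the hypothesis of Theorem \ref{main} is optimal. Call $\zeta$ \emph{flat} if $0<\inf\zeta\le\sup\zeta<\infty$.

\begin{thm}\label{sharp}
Let $v_n=\varphi(|n|)$ with $\varphi$ nonincreasing, and suppose $\|v\|_*=\infty$. Then for every deterministic $U$, almost surely $H_\omega\zeta=0$ has no flat solution.
\end{thm}

\begin{thm}\label{born}
Let $d\ge4$ and let $v\ge0$ be any bounded envelope. The following are equivalent.
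\begin{itemize}
\item[(a)] For some $\lambda>0$ and some deterministic $U$, the equation $(-\Delta+\lambda v\omega+U)\zeta=0$ has a flat solution with positive probability.
\item[(b)] For all small $\lambda>0$ there is a deterministic $U=\mathcal O(\lambda^2v^2)$ such that $-\Delta+\lambda v\omega+U$ satisfies {\rm(i)} and {\rm(ii)} with $\delta=\sqrt\lambda$, with probability tending to $1$ as $\lambda\to0$.
\item[(c)] Almost surely, $\sum_mG_0(n,m)v_m\omega_m$ converges for every $n$ and is bounded in $n$.
\end{itemize}
\end{thm}

\begin{rmk}
\begin{itemize}
\item Theorem \ref{sharp} excludes $\alpha=0$ in every dimension, and $\alpha\le\frac12$ for $d=3$. It also excludes the bound $G\asymp G_0$, since any limit point of $G(\cdot,n')/G(0,n')$ as $|n'|\to\infty$ would be a flat solution.
\item The rate $(\log|n|)^{-2/d}$ is the one Molchanov and Vainberg \cite{MV10} found for the finiteness of the negative spectrum of a perturbed Anderson Hamiltonian. In both problems it comes from cubes on which $\omega$ is constant.
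\item We do not know whether Theorem \ref{born} holds for $d=3$. We make no claim about the spectral type of $H_\omega$.
\end{itemize}
\end{rmk}

The potential $U$ in Theorem \ref{main} is explicit only to leading order. For power decay and $d\ge4$, an explicit renormalization of finite order also works, as Bourgain predicted. For a finite $\Lambda\subset\Z^d$ put $V(n)=|n|^{-\alpha}\omega_n\one_\Lambda(n)$, $u_0=1$, and
\begin{equation}\label{rec}
U^{(k)}=-\E[Vu_{k-1}],\qquad u_k=-G_0\Big(Vu_{k-1}+\sum_{j=1}^kU^{(j)}u_{k-j}\Big)\qquad(k\ge1).
\end{equation}
Then $U^{(2)}=\sigma|n|^{-2\alpha}\one_\Lambda$, and the symmetry $\omega\to-\omega$ gives $U^{(k)}=0$ for odd $k$.

\begin{thm}\label{explicit}
Let $d\ge4$ and $0<\alpha\le1$. As $\Lambda\uparrow\Z^d$, each $U^{(k)}$ converges pointwise to a limit that is $\mathcal O_{k,\alpha}(|n|^{-2\alpha})$. Using these limits, take
\[
v_n=\kappa|n|^{-\alpha},\qquad U=\sum_{2\le k\le2/\alpha}\kappa^kU^{(k)} .
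\]
Then for all $p\ge1$ and $0<\kappa\le\delta\le\delta_0$, {\rm(i)} and {\rm(ii)} hold with probability at least $1-C_{d,\alpha,p}(\kappa/\delta)^p$.
\end{thm}

\subsection{Ideas of the proof}
In \cite{Bou03,LSZ25} the Green's function is estimated first and the state is built from it. We reverse the order. A solution $\zeta\approx1$ conjugates $H_\omega$ to a divergence form operator with conductances $\zeta(x)\zeta(y)$, so elliptic theory gives $G\asymp G_0$. Flipping $\omega_y$ then changes $\zeta(x)$ by $\mathcal O(G_0(x,y)v_y)$. Hence $\zeta$ fluctuates no more than the first Born term does, and only its mean remains to be controlled. We choose $U$ by Brouwer's theorem so that this mean is exactly $1$.

The argument is circular, since it uses $\zeta\approx1$ to prove $\zeta\approx1$. Two devices close it. First, Talagrand's convex distance inequality shows that if $\zeta\approx1$ with probability $\frac14$, then $\zeta\approx1$ with probability close to $1$. The reason is that an average of good solutions solves a nearby equation. Second, the coupling constant is made one of the unknowns of the fixed point problem, as in Schaefer's fixed point theorem.

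Several ingredients come from elsewhere. Bounding the sensitivity to the noise by a Green's function is standard in stochastic homogenization \cite{GO11}. Random conductances obtained from a positive solution appear in the $H^{2|2}$ model \cite{DSZ10}. Fixing counterterms by a vanishing expectation and controlling fluctuations by a spectral gap is the method of \cite{LOTT21,HS23}, and our proof of Theorem \ref{explicit} follows that pattern.

\subsection{Structure of the paper}
In \S\ref{presec} we collect the deterministic estimates, and in \S\ref{consec} the concentration inequalities. The renormalization is constructed in \S\ref{rensec}. Theorems \ref{main} and \ref{asthm} are proved in \S\ref{mainsec}, Theorems \ref{sharp} and \ref{born} in \S\ref{sharpsec}, and Theorem \ref{explicit} in \S\ref{expsec}. Appendix \ref{app} contains the proofs of four technical lemmas.

\section{Preliminaries: the ground state transform}\label{presec}

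Let $\nabla$ be the discrete gradient, so that $-\Delta=\nabla^*\nabla$. When measuring distances we identify an edge with one of its endpoints. Recall from \cite[\S4.3]{LL10} that
\begin{equation}\label{free}
G_0(x,y)\asymp|x-y|^{2-d},\quad|\nabla G_0(x,y)|\lesssim|x-y|^{1-d},\quad|\nabla G_0\nabla^*(x,y)|\lesssim|x-y|^{-d}.
\end{equation}
For positive conductances $a$ on the edges, let
\[
L_af(x)=\nabla^*a\nabla f(x)=\sum_{y\sim x}a_{xy}(f(x)-f(y)).
\]
We use the \emph{maximum principle}: if $F\ge0$, $(L_a+F)f\ge0$ and $\liminf_{|x|\to\infty}f\ge0$, then $f\ge0$. We also use the following standard consequences of the Gaussian heat kernel bounds and the Harnack inequality.

\begin{lem}[\cite{Del99}; see also \cite{Bar17}]\label{DGNM}
Let $e^{-2K}\le a\le e^{2K}$. Then $L_a$ has a symmetric Green's function $g_a$, and $g_a\asymp_KG_0$. There is $\gamma=\gamma(d,K)\in(0,\frac14]$ such that, if $L_af=0$ on $\{z:|z-x|\le R\}$ and $|x-x'|\le R/2$, then
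\[
|f(x)-f(x')|\lesssim_K(|x-x'|/R)^\gamma\sup_{|z-x|\le R}|f(z)|.
\]
\end{lem}

Fix $\gamma=\gamma(d,3)$ and set $\Gamma(x,x';y)=\sup|g_a(x,y)-g_a(x',y)|$, the supremum being over $e^{-6}\le a\le e^6$. Then
\begin{equation}\label{Gamma}
\Gamma(x,x';y)\lesssim G_0(x,y)+G_0(x',y),\qquad
\Gamma(x,x';y)\lesssim|x-x'|^\gamma\big(|x-y|^{2-d-\gamma}+|x'-y|^{2-d-\gamma}\big).
\end{equation}
The second bound is the H\"older estimate if $|x-y|\ge8|x-x'|$, and follows from the first otherwise.

\begin{lem}\label{contrast}
If $e^{-6}\le a\le e^6$, then $|g_a-G_0|\lesssim\|a-1\|_\infty G_0$.
\end{lem}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

If $\zeta>0$ solves $(-\Delta+W)\zeta=0$, a direct computation gives
\begin{equation}\label{gst}
\zeta\cdot(-\Delta+W)(\zeta f)=L_af,\qquad a_{xy}=\zeta(x)\zeta(y).
\end{equation}

\begin{lem}\label{green}
Suppose $(-\Delta+W)\zeta=0$ and $\|\log\zeta\|_\infty\le\delta\le3$.
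\begin{itemize}
\item[(1)] The operator $-\Delta+W$ is nonnegative, its Green's function is $G(x,y)=\zeta(x)g_a(x,y)\zeta(y)$, and $|G-G_0|\lesssim\delta G_0$.
\item[(2)] There is $\varepsilon_0=\varepsilon_0(d)>0$ such that, if $\varepsilon:=\|G_0|F|\|_\infty\le\varepsilon_0$, then $(-\Delta+W+F)\zeta'=0$ has a positive solution with $\|\log\zeta'-\log\zeta\|_\infty\lesssim\varepsilon$. If $F$ has finite support, then $\zeta'-\zeta\to0$ at infinity.
\end{itemize}
\end{lem}
\begin{proof}
Part (1) follows from \eqref{gst}, the maximum principle and Lemma \ref{contrast}. By (1), the operator $GF$ has norm $\mathcal O(\varepsilon)$ on $\ell^\infty$. So $\zeta'=\sum_{k\ge0}(-GF)^k\zeta=\zeta-GF\zeta'$ has the properties in (2).
\end{proof}

Now let $W$ have finite support. By \eqref{gst} and the maximum principle, $(-\Delta+W)\zeta=0$ has at most one positive solution that tends to $1$ at infinity. If it exists, we call it $\zeta_W$, write $G_W$ for the Green's function, and set
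\[
h_W=\log\zeta_W,\qquad\Phi(W)=\|h_W\|_\infty .
\]
Otherwise $\Phi(W)=\infty$. Define the cutoff $\rho(W)=\min\{1,(2-\Phi(W))_+\}$, with the convention that $\rho(W)\zeta_W=0$ when $\rho(W)=0$.

\begin{lem}\label{lip}
Let $W,W'$ have finite support.
\begin{itemize}
\item[(1)] If $\Phi(W),\Phi(W')\le2$, then $\zeta_{W'}-\zeta_W=G_W(W-W')\zeta_{W'}$, and $u=h_{W'}-h_W$ satisfies
\[
|u(x)|\lesssim\sum_yG_0(x,y)|W_y-W'_y|,\qquad|u(x)-u(x')|\lesssim\sum_y\Gamma(x,x';y)|W_y-W'_y|.
\]
\item[(2)] In all cases, $|\rho(W)-\rho(W')|+\|\rho(W)\zeta_W-\rho(W')\zeta_{W'}\|_\infty\lesssim\|G_0|W-W'|\|_\infty$.
\end{itemize}
\end{lem}
\begin{proof}
(1) Let $a$ be the conductances of $\zeta_W$. The ratio $f=\zeta_{W'}/\zeta_W$ tends to $1$, and $L_af=\zeta_W\zeta_{W'}(W-W')$ by \eqref{gst}. Hence $f=1+g_a[\zeta_W\zeta_{W'}(W-W')]$. This is the stated identity. It also gives the bounds, because $u=\log f$ and $e^{-4}\le f\le e^4$.

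(2) If both cutoffs vanish there is nothing to prove, so assume $\Phi(W)<2$. If $\|G_0|W-W'|\|_\infty\le\varepsilon_0$, apply Lemma \ref{green}(2). Otherwise use that the left side is bounded.
\end{proof}

\section{Concentration inequalities}\label{consec}

Let $\Lambda$ be finite. For $B\subset\{\pm1\}^\Lambda$, let $d_T(\omega,B)$ be the minimum of $\|\theta\|_2$ over the vectors $\theta_y=\nu\{\omega':\omega'_y\ne\omega_y\}$, where $\nu$ runs over the probability measures on $B$. Talagrand's inequality \cite[Theorem 4.1.1]{Tal95} gives
\begin{equation}\label{tal}
\PP(B)\,\PP(d_T(\cdot,B)>t)\le e^{-t^2/4}.
\end{equation}
For $b:\Z^d\to[0,\infty)$ define
\[
N(b,t)=\sup\Big\{\sum_yb_y\theta_y:\ 0\le\theta\le1,\ \|\theta\|_2\le t\Big\},\qquad N_x(t)=N\big(G_0(x,\cdot)v,\,t\big).
\]
Note that $N(b,1)=\|b\|_2$, and that $N(b,\lambda t)\le\lambda N(b,t)$ for $\lambda\ge1$. We say that $f$ is \emph{$b$-Lipschitz} on a set if $|f(\omega)-f(\omega')|\le\sum_yb_y\one_{\{\omega_y\ne\omega'_y\}}$ for all $\omega,\omega'$ in that set.

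\begin{lem}\label{conc}
Let $\rho:\{\pm1\}^\Lambda\to[0,1]$ satisfy $Z=\E\rho\ge\frac12$, and let $d\Q=Z^{-1}\rho\,d\PP$. If $f$ is $b$-Lipschitz on $\{\rho>0\}$, then $\E_\Q|f-\E_\Q f|\lesssim\|b\|_2$, and
\[
\Q\big(|f-\E_\Q f|>CN(b,t)\big)\le16e^{-t^2/4}\qquad(t\ge1).
\]
\end{lem}
\begin{proof}
Let $M$ be a $\Q$-median of $f$ and $B=\{\rho>0,\ f\le M\}$. Then $\PP(B)\ge Z\,\Q(B)\ge\frac14$. If $\rho(\omega)>0$ and $d_T(\omega,B)\le t$, averaging the Lipschitz bound over the optimal $\nu$ gives $f(\omega)\le M+N(b,t)$. The same argument applies to $-f$. Since $\Q\le2\PP$, \eqref{tal} yields
\[
\Q(|f-M|>N(b,t))\le16e^{-t^2/4}.
\]
Integrating, with $N(b,t)\le t\|b\|_2$ for $t\ge1$, gives $\E_\Q|f-M|\lesssim\|b\|_2$. Both claims follow.
\end{proof}

The quantity that enters the proof of Theorem \ref{main} is the following. For $d=3$ let $\mm(v)=\|v\|_*$. For $d\ge4$ let
\[
\mm(v)=\inf\Big\{\sup_xN_x(t_x):\ t_x\ge1,\ \sum_xe^{-t_x^2/4}\le\tfrac1{32}\Big\}.
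\]
It is monotone and homogeneous in $v$.

\begin{lem}\label{Nbound}
We have $\mm(v)\lesssim\|v\|_*$, and $\sup_xN_x(t)\lesssim\mm(v)\,t^{2/q}$ for $t\ge1$.
\end{lem}

\begin{lem}\label{entropy}
Let $d=3$ and $\|v\|_*\le\kappa$. In the pseudometric $D(x,x')=\|\Gamma(x,x';\cdot)v\|_2$, the set $\Z^3$ has diameter $\lesssim\kappa$. For $0<\eta\le\kappa$ it is covered by $\mathcal N(\eta)\le(2\kappa/\eta)^C$ balls of radius $\eta$.
\end{lem}

Both lemmas are proved in Appendix \ref{app}.

\begin{lem}\label{unif}
Let $\mm(v)\le\kappa$, and let $\rho,\Q$ be as in Lemma \ref{conc}. Suppose that, on $\{\rho>0\}$, each $f_x$ ($x\in\Z^d$) is $G_0(x,\cdot)v$-Lipschitz and each $f_x-f_{x'}$ is $\Gamma(x,x';\cdot)v$-Lipschitz. Then $X_x=f_x-\E_\Q f_x$ satisfies $\Q(\sup_x|X_x|\le C\kappa)\ge\frac12$.
\end{lem}
\begin{proof}
For $d\ge4$, choose admissible $t_x$ with $N_x(t_x)\le2\kappa$, and sum the bound of Lemma \ref{conc} over $x$.

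For $d=3$, Lemma \ref{conc} gives $\Q(|X_x-X_{x'}|>CtD(x,x'))\le16e^{-t^2/4}$, so the increments are sub-Gaussian. Dudley's entropy bound \cite[Chapter 11]{LT91} and Lemma \ref{entropy} give
\[
\E_\Q\sup_x|X_x-X_0|\lesssim\int_0^{C\kappa}\sqrt{\log\mathcal N(\eta)}\,d\eta\lesssim\kappa .
\]
Also $\E_\Q|X_0|\lesssim N_0(1)\lesssim\kappa$. Markov's inequality completes the proof.
\end{proof}

\section{The non-perturbative renormalization}\label{rensec}

\begin{prop}\label{finite}
There are $\kappa_0,\delta_0,c,C>0$, depending only on $d$, with the following property. If $v$ is supported in a finite set $\Lambda$ and $\mm(v)\le\kappa\le\kappa_0$, then there is $U$ satisfying \eqref{Uasym} such that
\begin{equation}\label{tail}
\PP\big(\Phi(v\omega+U)>\delta\big)\le\exp\big(-c(\delta/\kappa)^q\big)\qquad(C\kappa\le\delta\le\delta_0).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the fixed point.} For $s\in[0,1]$ and $U\in\R^\Lambda$ put $W_\omega=sv\omega+U$. We write $\Phi,\rho,\zeta,h$ for the random objects attached to $W_\omega$. Define
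\[
Z(s,U)=\E\rho,\qquad T_x(s,U)=-\frac{sv_x\,\E[\omega_x\rho\,\zeta(x)]}{\max\{\E[\rho\,\zeta(x)],\ e^{-2}/2\}}\qquad(x\in\Lambda).
\]
These maps are continuous by Lemma \ref{lip}(2). By the same lemma, flipping $\omega_x$ changes $\rho\,\zeta(x)$ by $\mathcal O(v_x)$. Hence $|T_x|\le C_1v_x^2$ for all $s$ and $U$, with $C_1=C_1(d)$.

Let $\tau:[0,1]\to[0,1]$ be continuous, with $\tau=0$ on $[0,\frac12]$ and $\tau=1$ on $[\frac34,1]$. The map $(s,U)\mapsto(\tau(Z),T)$ sends the compact convex set $[0,1]\times\{U:|U|\le C_1v^2\}$ into itself. By Brouwer's theorem it has a fixed point $(s,U)$, which we keep for the rest of the proof.

If $Z\le\frac12$, then $s=0$. This forces $U=0$, hence $\zeta\equiv1$ and $Z=1$, a contradiction. So $Z>\frac12$, and we may set $d\Q=Z^{-1}\rho\,d\PP$.

\emph{Step 2: the mean.} Let $m(x)=\E[\rho\,\zeta(x)]$. Then $m\ge e^{-2}Z>e^{-2}/2$, so the equation $U=T$ reads
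\begin{equation}\label{ward}
sv_x\,\E[\omega_x\rho\,\zeta(x)]+U_x\,m(x)=0 .
\end{equation}
The left side equals $\E[\rho\,W_\omega(x)\zeta(x)]=\Delta m(x)$. Outside $\Lambda$ we have $\Delta m=0$ as well, and $m\to Z$ at infinity. Therefore $m\equiv Z$, that is,
\begin{equation}\label{mean}
\E_\Q\,e^{h(x)}=1\qquad\text{for all }x\in\Z^d .
\end{equation}

\emph{Step 3: the fluctuations.} We have $|W_\omega(y)-W_{\omega'}(y)|\le2v_y\one_{\{\omega_y\ne\omega'_y\}}$. By Lemma \ref{lip}(1), a fixed multiple of the family $h(x)$ satisfies the hypotheses of Lemma \ref{unif}. Let $X_x=h(x)-\E_\Q h(x)$. Since $|X_x|\le4$ on $\{\rho>0\}$, Jensen's inequality and Lemmas \ref{conc} and \ref{Nbound} give
\[
1\le\E_\Q e^{X_x}\le1+e^4\,\E_\Q|X_x|\le1+C\kappa .
\]
By \eqref{mean}, $\E_\Q h(x)=-\log\E_\Q e^{X_x}=\mathcal O(\kappa)$, uniformly in $x$. Lemma \ref{unif} now gives a constant $C_2$ such that $B=\{\Phi\le C_2\kappa\}$ has $\Q(B)\ge\frac12$. Hence $\PP(B)\ge\frac14$. We take $\kappa_0\le1/C_2$.

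\emph{Step 4: from probability $\frac14$ to high probability.} Let $t\ge1$ and $d_T(\omega,B)\le t$, with optimal $\nu$ and $\theta$. Consider the average
\[
\psi=\int_B\zeta_{W_{\omega'}}\,d\nu(\omega').
\]
It tends to $1$ at infinity and satisfies $\|\log\psi\|_\infty\le C_2\kappa$. Moreover
\[
(-\Delta+W_\omega)\psi=\int_B(W_\omega-W_{\omega'})\,\zeta_{W_{\omega'}}\,d\nu(\omega')=:F\psi,\qquad|F_y|\le2e^2v_y\theta_y .
\]
Thus $\psi=\zeta_{W_\omega-F}$, and $\|G_0|F|\|_\infty\lesssim\sup_xN_x(t)\lesssim\kappa t^{2/q}$ by Lemma \ref{Nbound}. If $\kappa t^{2/q}\le c_1$ for a small $c_1(d)$, Lemma \ref{green}(2) gives $\Phi(W_\omega)\le C_3\kappa t^{2/q}$. By \eqref{tal},
\begin{equation}\label{tail2}
\PP\big(\Phi>C_3\kappa t^{2/q}\big)\le4e^{-t^2/4}\qquad(t\ge1,\ \kappa t^{2/q}\le c_1).
\end{equation}
Take $t=4$. For small $\kappa_0$ we get $Z\ge\PP(\Phi\le1)\ge1-4e^{-4}>\frac34$, and so $s=1$. Now \eqref{tail} follows from \eqref{tail2} with $t=(\delta/C_3\kappa)^{q/2}$, since $4e^{-t^2/4}\le e^{-t^2/8}$ for $t\ge4$.

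\emph{Step 5: the size of $U$.} Let $\Psi=\Phi\wedge1$. Integrating \eqref{tail} gives $1-Z\le\E\Psi\lesssim\kappa$. Let the superscripts $\pm$ indicate that $\omega_x$ has been set to $\pm1$. We claim that
\[
\rho^+\zeta^+(x)-\rho^-\zeta^-(x)=-2v_x\big(\sigma+\mathcal O(\Psi^++\Psi^-)\big).
\]
If $\Phi^+,\Phi^-\le1$, the left side equals $-2v_xG_{W^-}(x,x)\zeta^+(x)$ by Lemma \ref{lip}(1), and Lemma \ref{green}(1) applies. Otherwise $\Psi^++\Psi^-\ge1$, and Lemma \ref{lip}(2) applies. Taking expectations gives $\E[\omega_x\rho\,\zeta(x)]=-v_x(\sigma+\mathcal O(\kappa))$. Inserting this and $m\equiv Z$ in \eqref{ward} proves \eqref{Uasym}.
\end{proof}

\section{Green's function and extended states: Proof of Theorems \ref{main} and \ref{asthm}}\label{mainsec}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{Nbound}, it suffices to prove the theorem under the hypothesis $\mm(v)\le\kappa\le\kappa_0$. Apply Proposition \ref{finite} to $v^j=v\one_{\{|n|\le j\}}$, obtaining potentials $U^j$. By \eqref{Uasym} we may pass to a subsequence along which $U^j\to U$ pointwise, and $U$ satisfies \eqref{Uasym}.

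Fix $\delta$ and let $\Omega_j=\{\Phi(v^j\omega+U^j)\le\delta\}$. Then
\[
\PP(\limsup_j\Omega_j)\ge\limsup_j\PP(\Omega_j)\ge1-\exp(-c(\delta/\kappa)^q).
\]
If $\omega$ lies in infinitely many $\Omega_j$, a subsequence of the corresponding solutions converges pointwise to some $\zeta$ with $H_\omega\zeta=0$ and $\|\log\zeta\|_\infty\le\delta$. This is (ii), and (i) follows from Lemma \ref{green}(1).
\end{proof}

By the same compactness, the event $\{\exists\,\zeta>0:\ H_\omega\zeta=0,\ \|\log\zeta\|_\infty\le K\}$ is closed in the product topology for every $K$. In particular it is measurable.

\begin{proof}[Proof of Theorem \ref{asthm}]
We may assume $C\kappa_0\le\delta_0\le\frac12$. Apply Theorem \ref{main} to $\tilde v=v\one_{\{|n|>R\}}$ with $\delta=\delta_0$. This gives a potential $\tilde U$ and an event $\Omega$ of positive probability on which (i) and (ii) hold. By Kolmogorov's zero--one law, almost every $\omega$ differs from some $\tilde\omega\in\Omega$ at only finitely many sites. We choose $\tilde\omega$ measurably, by enumerating the finite sets. Let $\tilde\zeta$ and $\tilde G$ be the state and the Green's function of $\tilde H=-\Delta+\tilde v\tilde\omega+\tilde U$.

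Let $w_n=v_n^2e^{-|n|}$, and let $H_t$ be the operator \eqref{model} with $U=\tilde U+tw$. Then $H_t=\tilde H+F_t$, where $F_t=F_0+tw$ and $F_0$ has finite support contained in $\{w>0\}$. Since $F_t\in\ell^1$, the operator $\tilde GF_t$ is compact on $\ell^\infty$, and its range consists of functions tending to zero.

For large $t$ we have $F_t\ge0$. If then $u=-\tilde GF_tu$, the function $u$ tends to zero and solves $H_tu=0$, so $u=0$ by \eqref{gst} and the maximum principle. Thus $I+\tilde GF_t$ is invertible for large $t$. By the analytic Fredholm theorem, it is invertible for all $t$ outside a discrete set depending on $\omega$. By Fubini's theorem, there is a deterministic $t\in[0,1]$ for which it is invertible almost surely. Fix this $t$.

The function $\zeta=(I+\tilde GF_t)^{-1}\tilde\zeta$ is bounded and solves $H_t\zeta=0$. Also $\zeta-\tilde\zeta\to0$ at infinity, so $\liminf\zeta\ge e^{-1/2}>\frac12$. Likewise $G=(I+\tilde GF_t)^{-1}\tilde G$ is the Green's function of $H_t$. It has bounded entries and satisfies
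\[
G=\tilde G-\tilde GF_t\tilde G+\tilde GF_tGF_t\tilde G .
\]
Since $F_t$ decays exponentially, the last two kernels are at most $C_\omega(|n||n'|)^{2-d}$. Finally, $|n||n'|\ge\frac12|n-n'|$.
\end{proof}

\section{Optimality: Proof of Theorems \ref{sharp} and \ref{born}}\label{sharpsec}

In this section $v$ is bounded, and constants may depend on $v$. For $\theta:\Z^d\to[0,1]$ we call $\|\theta\|_2^2$ its \emph{cost}, and $\sum_yG_0(x,y)v_y\theta_y$ its \emph{gain} at $x$. An \emph{$(M,R)$-family} is a finite collection of pairs $(x_j,\theta^j)$ such that
\begin{itemize}
\item the $\theta^j$ have disjoint finite supports in $\{|y|>R\}$;
\item each $\theta^j$ has gain at least $M$ at $x_j$;
\item $\sum_j\exp(-\|\theta^j\|_2^2)\ge\frac12$.
\end{itemize}

\begin{lem}\label{tilt}
If $v$ satisfies {\rm(a)} or {\rm(c)} of Theorem \ref{born} (here $d\ge3$), then there are $M,R$ for which no $(M,R)$-family exists.
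\end{lem}
\begin{proof}
We first find an event $A$ with $p=\PP(A)>0$ and a constant $M_0$ such that
\begin{equation}\label{mono}
\sup_x\sum_yG_0(x,y)v_y(\omega'_y-\omega_y)\le M_0
\end{equation}
whenever $\omega\le\omega'$ both lie in $A$ and differ at finitely many sites.

Under (c), let $A$ be the event that the series is bounded by a large constant. Under (a), let $A$ be the event that there is a solution with $\|\log\zeta\|_\infty\le K$, where $K$ is large. Let $\zeta,\zeta'$ be such solutions for $\omega,\omega'$, and let $a'$ be the conductances of $\zeta'$. By \eqref{gst}, $f=\zeta/\zeta'>0$ satisfies $L_{a'}f=\lambda\zeta\zeta'v(\omega'-\omega)$. The maximum principle gives $g_{a'}L_{a'}f\le f\le e^{2K}$, and \eqref{mono} follows from Lemma \ref{DGNM}.

Choose $\eta>0$ with $2\eta+\sqrt{3\eta}\le p/2$. Then choose $R$ and an event $A_0$, depending only on the sites $|y|\le R$, with $\PP(A\triangle A_0)\le\eta$. Suppose that an $(M,R)$-family exists. Independently of $\omega$, pick an index $J$ with probabilities $\pi_j$ proportional to $\exp(-\|\theta^j\|_2^2)$. Obtain $\omega'\ge\omega$ by resetting each $\omega_y$ to $+1$, independently, with probability $\theta^J_y$.

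The law of $\omega'$ has density $\mathcal D=\sum_j\pi_j\prod_y(1+\theta^j_y\omega_y)$ with respect to $\PP$. Since the supports are disjoint,
\[
\E\mathcal D^2\le1+\sum_j\pi_j^2e^{\|\theta^j\|_2^2}\le3 .
\]
So $\omega'\in A\triangle A_0$ has probability at most $\sqrt{3\eta}$. Also $\omega\in A_0$ if and only if $\omega'\in A_0$. Hence $\omega$ and $\omega'$ both lie in $A$ with probability at least $p-2\eta-\sqrt{3\eta}\ge p/2$.

Given $J$, the sum $S=\sum_yG_0(x_J,y)v_y(\omega'_y-\omega_y)$ has mean at least $M$, and its terms are independent with values in $[0,2\sigma\|v\|_\infty]$. By Chebyshev's inequality, $S\le M/2$ has probability at most $8\sigma\|v\|_\infty/M$. For large $M$ this contradicts \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Lemma \ref{tilt}, it suffices to construct an $(M,R)$-family for all $M$ and $R$.

Let $d\ge4$. For large $L$, the region $\{R<|y|\le L\}$ contains $L$ disjoint cubes of radius $\lfloor\sqrt L\rfloor$, with centers $x_j$, and $v\ge\varphi(L)$ on it.
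\begin{itemize}
\item If $d\ge5$, let $\theta^j$ be the indicator of $\{|y-x_j|\le c(\log L)^{1/d}\}$. Its gain is $\gtrsim\varphi(L)(\log L)^{2/d}$.
\item If $d=4$, let $\theta^j_y=c|y-x_j|^{-2}$ on the $j$th cube. Its gain is $\gtrsim\varphi(L)\log L$.
\end{itemize}
For small $c$ each cost is at most $\log L$. Since $\|v\|_*=\infty$, the gains exceed $M$ for a suitable large $L$.

Let $d=3$. By monotonicity, $\|v\|_*=\infty$ is equivalent to $\sum v_y^2|y|^{-2}=\infty$. Put $b_y=G_0(0,y)v_y\one_{\{R<|y|\le L\}}$, and take the single pair $(0,\,b/(2\|b\|_2))$. Its cost is $\frac14$, and its gain $\frac12\|b\|_2$ tends to infinity with $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{born}]
We show that each condition is equivalent to $\mm(v)<\infty$.

Suppose $\mm(v)<\infty$. Then (b) holds because Theorem \ref{main} was proved in terms of $\mm$, and (b) implies (a). The series in (c) converges almost surely, since $\|G_0(x,\cdot)v\|_2=N_x(1)<\infty$. Apply Lemma \ref{conc} with $\rho=1$ to its partial sums, and pass to the limit. The sum at $x$ exceeds $CN_x(t_x)$ in modulus with probability at most $16e^{-t_x^2/4}$, so (c) follows from the Borel--Cantelli lemma.

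Conversely, assume (a) or (c), and fix $M,R$ as in Lemma \ref{tilt}. Constants may now depend on $M$ and $R$.

\emph{Step 1.} We claim that
\begin{equation}\label{far}
\sup_x\sum_{|y-x|>r}G_0(x,y)^2v_y^2\lesssim\frac1{\log r}\qquad(r\ge2).
\end{equation}
For $d\ge5$ this holds because $v$ is bounded. Let $d=4$, and let $s^2$ be the average of $v^2$ over a dyadic cube of side $L=16^k$. It suffices to show that $s\lesssim1/\log L$, since \eqref{far} then follows by summing over dyadic shells. So assume that $L$ is large and $s\ge1/\log L$.

Of the $L^2$ dyadic subcubes of side $L^{1/2}$, at least $s^2L^2/(2\|v\|_\infty^2)$ have average at least $s^2/2$. Choose $L$ of these, say $Q_j$, that avoid $\{|y|\le R\}$. In $Q_j$, pass repeatedly to a dyadic child with average at least $s^2/2$, ending at a point $x_j$. Let
\[
b_y=v_y\,(|y-x_j|+L^{1/4})^{-2}\,\one_{Q_j}(y).
\]
Summing over the cubes of this chain whose sides lie between $L^{1/4}$ and $L^{1/2}$ gives $\|b\|_2^2\gtrsim s^2\log L$. Put $\theta^j=\sqrt{\log L}\;b/\|b\|_2$. Then $\theta^j\lesssim L^{-1/2}\log L$, so $\theta^j\le1$. Its cost is $\log L$, and its gain at $x_j$ is $\gtrsim\sqrt{\log L}\,\|b\|_2\gtrsim s\log L$. As no $(M,R)$-family exists, $s\log L\lesssim M$. This proves \eqref{far}.

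\emph{Step 2.} Let $M'>M$. Let $I_x\in[0,\infty]$ be the infimum of the cost over all finitely supported $\theta$ with gain at least $M'$ at $x$, and put $J_x=I_x+1$. If $J_x<\infty$, choose such a $\theta$ of cost at most $J_x$, and restrict it to
\[
B_x=\{y:|y-x|\le r_x\},\qquad r_x=2e^{J_x/(d+1)} .
\]
By \eqref{far} and the Cauchy--Schwarz inequality, the restriction lowers the gain by at most a constant independent of $x$ and $M'$. Fix $M'$ so large that the remaining gain is at least $M$.

We claim that $\sum_xe^{-2J_x}<\infty$. If $B_x$ meets $\{|y|\le R\}$, then $|x|\lesssim r_x$, so $e^{-J_x}\lesssim|x|^{-d-1}$. Such $x$ contribute a finite amount. Now take any finite set $S$ of the other $x$ with $J_x<\infty$. Run through $S$ in order of increasing $J_x$, and keep $x$ if $B_x$ is disjoint from the balls already kept. Since no $(M,R)$-family exists, the kept points $x'$ satisfy $\sum e^{-J_{x'}}<\frac12$. Each $x\in S$ has a kept point $x'$ with $J_{x'}\le J_x$ and $|x-x'|\le2r_x$, and then
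\[
e^{-2J_x}\lesssim e^{-J_{x'}}|x-x'|^{-d-1}.
\]
Hence $\sum_{x\in S}e^{-2J_x}\lesssim1$, uniformly in $S$, which proves the claim.

Finally, set $t_x^2=T+8J_x$ if $J_x<\infty$, and $t_x^2=T+|x|$ otherwise. For large $T$ we have $\sum e^{-t_x^2/4}\le\frac1{32}$. By the definition of $I_x$, $N_x(t)\le M'$ whenever $t^2<I_x$. So $N_x(t_x)\lesssim M'$ if $I_x\ge1$. If $I_x<1$, then $N_x(t_x)\lesssim N_x(1)\lesssim1$ by \eqref{far}. Thus $\mm(v)<\infty$.
\end{proof}

\section{Renormalization of finite order: Proof of Theorem \ref{explicit}}\label{expsec}

In this section $d\ge4$. The letter $\varepsilon$ denotes an arbitrarily small positive number, which may change from line to line. Constants may depend on $\alpha,k,p,\varepsilon$, but not on $\Lambda$. Let $\beta_k=k\alpha\wedge2$, so that $\beta_{i+j}\le\beta_i+\beta_j$.

\begin{lem}\label{conv}
Let $s\in\{d-1,d\}$, $1<b<d$ and $0\le\beta\le2$. Then
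\[
\sum_z|x-z|^{-s}|z-y|^{-b}(|z|\wedge|y|)^{-\beta}\lesssim_{b}|x-y|^{d-s-b+\varepsilon}(|x|\wedge|y|)^{-\beta}.
\]
\end{lem}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{prop}\label{uk}
For all $k\ge0$ and $p<\infty$ we have $\|u_k(x)\|_{L^p}\lesssim|x|^{-\beta_k+\varepsilon}$, and $u_k(x)$ converges in $L^p$ as $\Lambda\uparrow\Z^d$.
\end{prop}
\begin{proof}
By induction from \eqref{rec}, $u_k(x)$ is a polynomial in $\omega$ of degree at most $k$, and $\E u_k=0$ for $k\ge1$. By Bonami's inequality $\|f\|_{L^p}\le(p-1)^{k/2}\|f\|_{L^2}$ ($p\ge2$) for such polynomials \cite[Chapter 9]{ODo14}, it suffices to treat $p=2$. The case $k=0$ is trivial. Let $k\ge1$, and assume the proposition for all orders below $k$.

Fix $\Lambda$ and let $W=\kappa V+\sum_{j\le k}\kappa^jU^{(j)}$. For $\kappa$ near $0$, depending on $\Lambda$, the function $\zeta_W=(I+G_0W)^{-1}1$ is analytic in $\kappa$ with values in $\ell^\infty$. Its Taylor coefficients up to order $k$ are $u_0,\dots,u_k$. Let $a$ be its conductances and $\xi=a-1$. Since $\Pi=\nabla G_0\nabla^*$ is an orthogonal projection on $\ell^2$, and $\nabla G_0(\cdot,y)\in\ell^2$, we have the convergent expansion
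\[
g_a=G_0+\sum_{m\ge1}(-1)^mG_0\nabla^*\xi\,(\Pi\xi)^{m-1}\nabla G_0 .
\]
For $1\le j<k$, the coefficient of $\kappa^j$ in $g_a$ is therefore a finite sum of terms
\[
\pm G_0\nabla^*\xi_{i_1}\Pi\xi_{i_2}\cdots\Pi\xi_{i_m}\nabla G_0,\qquad i_1+\dots+i_m=j,\quad i_1,\dots,i_m\ge1 .
\]
Here $\xi_i$ is the coefficient of $\kappa^i$ in $\xi$, and $\|\xi_i(z)\|_{L^p}\lesssim|z|^{-\beta_i+\varepsilon}$ by the induction hypothesis.

We estimate each term from right to left, using H\"older's inequality, \eqref{free} and Lemma \ref{conv}. The lemma is applied with $b=d-1-\varepsilon$, with $s=d$ for each factor $\Pi$, and with $s=d-1$ for $G_0\nabla^*$. The accumulated exponent $\beta$ is lowered to $2$ whenever it exceeds $2$. It follows that the coefficient $G^{(j)}$ of $\kappa^j$ in $G_W=\zeta_Wg_a\zeta_W$ satisfies
\begin{equation}\label{Gj}
\|G^{(j)}(x,y)\|_{L^p}\lesssim|x-y|^{2-d+\varepsilon}(|x|\wedge|y|)^{-\beta_j+\varepsilon}\qquad(0\le j<k).
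\end{equation}

Let a superscript $y$ indicate that $\omega_y$ is flipped. Comparing the coefficients of $\kappa^k$ in the identity of Lemma \ref{lip}(1) gives
\begin{equation}\label{flip}
u_k^y(x)-u_k(x)=2V(y)\sum_{i+j=k-1}G^{(i)}(x,y)\,u^y_j(y).
\end{equation}
Since $\E u_k=0$, the Poincar\'e inequality $\operatorname{Var}f\le\frac14\sum_y\E|f^y-f|^2$ and \eqref{Gj} yield
\[
\E u_k(x)^2\lesssim\sum_y|y|^{-2\alpha}|x-y|^{4-2d+\varepsilon}(|x|\wedge|y|)^{-2\beta_{k-1}+\varepsilon}.
\]
The terms with $|y|\le|x|/2$ contribute $\lesssim|x|^{4-2d+\varepsilon}|x|^{d-2\beta_k}$, because $2\beta_k\le4\le d$. The other terms contribute $\lesssim|x|^{-2\alpha-2\beta_{k-1}+\varepsilon}$, because $2d-4\ge d$. Both amounts are $\lesssim|x|^{-2\beta_k+\varepsilon}$, as required.

All the sums above have summable majorants that do not depend on $\Lambda$. By the induction hypothesis and dominated convergence, the right side of \eqref{flip} converges in $L^2$ as $\Lambda\uparrow\Z^d$. The Poincar\'e inequality for the difference of two volumes, with dominated convergence in $y$, then shows that $u_k(x)$ is Cauchy in $L^2$.
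\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
By Proposition \ref{uk}, $U^{(j)}$ converges and $|U^{(j)}(x)|\lesssim|x|^{-\alpha-\beta_{j-1}+\varepsilon}$. For $j\ge3$ this is $\mathcal O(|x|^{-2\alpha})$. We now take $\Lambda=\Z^d$. The equations
\[
-\Delta u_k+Vu_{k-1}+\sum_{j=1}^kU^{(j)}u_{k-j}=0
\]
persist in the limit. Let $K=\lfloor2/\alpha\rfloor$ and $\psi=\sum_{k\le K}\kappa^ku_k$. Then
\[
H_\omega\psi=r:=\kappa^{K+1}Vu_K+\sum_{j,k\le K,\ j+k>K}\kappa^{j+k}U^{(j)}u_k .
\]
Since $(K+1)\alpha>2$, we can write $\alpha+\beta_K=2+3\eta$ with $\eta>0$. In the last sum $\beta_{j-1}+\beta_k\ge\beta_K$. Therefore
\[
\|r(x)\|_{L^p}\lesssim\kappa|x|^{-2-2\eta},\qquad\|\psi(x)-1\|_{L^p}\lesssim\kappa|x|^{-\alpha/2}.
\]
We may assume that $p$ is large. Fix a small $c=c(d,\alpha)$. By Markov's inequality and a union bound, outside an event of probability $\mathcal O((\kappa/\delta)^p)$ we have
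\[
|\psi(x)-1|\le c\delta,\qquad|r(x)|\le c\delta|x|^{-2-\eta}\qquad\text{for all }x.
\]
Then $F=r/\psi$ satisfies $\|G_0|F|\|_\infty\lesssim c\delta$, and $(H_\omega-F)\psi=0$. Lemma \ref{green}(2) gives (ii), and Lemma \ref{green}(1) gives (i).
\end{proof}

\appendix
\section{Proofs of technical lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{contrast}]
Let $f=g_a(\cdot,y)$ and $1\le r\le|z-y|/16$. Caccioppoli's inequality bounds $\sum_{|w-z|\le r}|\nabla f(w)|^2$ by $Cr^{d-2}$ times the squared oscillation of $f$ on $\{|w-z|\le4r\}$. With Lemma \ref{DGNM} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{cacc}
\sum_{|w-z|\le r}|\nabla f(w)|\lesssim r^{d-1}(r/|z-y|)^\gamma|z-y|^{2-d}.
\end{equation}
Covering the dyadic shells around $y$ by such balls, we get $\sum_{|w-y|\le r}|\nabla f(w)|\lesssim r$ for all $r\ge1$.

Let $R=|x-y|$. Use \eqref{cacc} with $z=x$ where $|w-x|\le R/16$. Elsewhere use $|w-x|\gtrsim R+|w-y|$. With $r$ running over powers of $2$,
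\[
\sum_w|x-w|^{1-d}|\nabla f(w)|\lesssim\sum_{r\le R}(r/R)^\gamma R^{2-d}+\sum_rr\,(R+r)^{1-d}\lesssim R^{2-d}.
\]
By \eqref{free}, $G_0\nabla^*((a-1)\nabla f)$ therefore converges absolutely and is $\mathcal O(\|a-1\|_\infty G_0(\cdot,y))$. It equals $G_0(\cdot,y)-f$, because both functions tend to zero and have the same Laplacian.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Nbound}]
Let $\kappa=\|v\|_*$. For $d\ge4$ we use $t_x^2=4(d+1)\ell(x)+C$, which is admissible in the definition of $\mm$ for large $C$.

\emph{The case $d\ge5$.} Let $0\le\theta\le1$ and $\|\theta\|_2\le t$. Splitting the sum at $|x-y|=r=t^{2/d}$ gives
\[
\sum_yG_0(x,y)\theta_y\lesssim r^2+t\,r^{2-d/2}\lesssim t^{4/d}.
\]
Since $\sigma v_x\le N_x(1)\le\mm(v)$, this proves the second claim. In $N_x(t_x)$, the sites with $|y|\ge|x|^{1/2}$ contribute $\lesssim\kappa\,\ell(x)^{-2/d}t_x^{4/d}\lesssim\kappa$. The other sites contribute $\lesssim\kappa|x|^{2-d}|x|^{d/2}\lesssim\kappa$.

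\emph{The case $d=4$.} The second claim follows from $N_x(t)\le tN_x(1)\le t\,\mm(v)$. Treating the regions $|y|\le|x|/2$, $|x|/2<|y|\le2|x|$ and $|y|>2|x|$ separately gives
\[
N_x(1)^2\lesssim\kappa^2\sum_y|x-y|^{-4}\ell(y)^{-2}\lesssim\kappa^2/\ell(x).
\]
Hence $N_x(t_x)\le t_xN_x(1)\lesssim\kappa$.

\emph{The case $d=3$.} Let $\varepsilon_j^2=2^j\max_{A_j}v^2$, so that $\sum\varepsilon_j^2=\kappa^2$. For $x\in A_k$,
\begin{equation}\label{shell}
\sum_{y\in A_j}\frac{v_y^2}{|x-y|^2}\lesssim\varepsilon_j^2\,(1\wedge4^{j-k}),\qquad
\sum_{y\in A_j}\frac{v_y^2}{|x-y|^{2+2\gamma}}\lesssim2^{-2\gamma k}\,2^{-2\gamma|j-k|}\,\varepsilon_j^2 .
\end{equation}
Indeed, $|x-y|\asymp2^{j\vee k}$ if $|j-k|\ge2$, and for $|j-k|\le1$ we use $2+2\gamma<3$. The first bound gives $N_x(t)\le tN_x(1)\lesssim t\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{entropy}]
The bound on the diameter follows from \eqref{Gamma} and \eqref{shell}. With $\varepsilon_j$ as above, put
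\[
\bar\varepsilon_k^{\,2}=\sum_j2^{-2\gamma|j-k|}\varepsilon_j^2,\qquad\tau_k=\sum_{j\le k}\bar\varepsilon_j^{\,2}.
\]
Then $\tau_k\lesssim\kappa^2$ and $\bar\varepsilon_k\le2\bar\varepsilon_{k+1}$. The second bounds in \eqref{Gamma} and \eqref{shell} give
\begin{equation}\label{within}
D(x,x')\lesssim(2^{-k}|x-x'|)^\gamma\,\bar\varepsilon_k\qquad(x,x'\in A_k).
\end{equation}
Let $x_k=(2^k,0,0)$ and $k<l$. Use the first bounds in \eqref{Gamma} and \eqref{shell} on the shells $A_j$ with $j\le l$, and the second bounds on the other shells. This gives
\[
D(x_k,x_l)^2\lesssim\sum_{j=k}^l\bar\varepsilon_j^{\,2}\lesssim\tau_l-\tau_k .
\]
So $\mathcal O(\kappa^2/\eta^2)$ balls of radius $C\eta$ cover all the points $x_k$. By \eqref{within}, after increasing $C$ they also cover every $A_k$ with $\bar\varepsilon_k\le\eta$. There remain $\mathcal O(\kappa^2/\eta^2)$ shells. By \eqref{within}, each of them is covered by $\mathcal O((\kappa/\eta)^{3/\gamma})$ balls of radius $C\eta$. Replacing $\eta$ by $\eta/C$ completes the proof.
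\end{proof}

\begin{proof}[Proof of Lemma \ref{conv}]
Let $r=|x|\wedge|y|$. Where $|z|>r/2$, the weight is $\lesssim r^{-\beta}$, and we use
\[
\sum_z|x-z|^{-s}|z-y|^{-b}\lesssim|x-y|^{d-s-b}\log(2|x-y|).
\]
This bound follows by separating the $z$ within distance $|x-y|/2$ of $x$ or of $y$ from the rest. The terms with $|z|\le r/2$ contribute
\[
\lesssim r^{d-\beta}|x|^{-s}|y|^{-b}\le r^{-\beta}(|x|\vee|y|)^{d-s-b}\lesssim r^{-\beta}|x-y|^{d-s-b},
\]
because $s,b\le d<s+b$.
\end{proof}

\end{document}
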